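\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dm}{\,d\mathfrak{m}}

\begin{document}

\title[Brezis-Nirenberg problems in low dimensions]
{Infinitely many solutions for fractional and classical Brezis-Nirenberg problems in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brezis-Nirenberg problem for the spectral fractional Laplacian $(-\Delta)^s$ is known to have infinitely many solutions when $N>6s$. We prove that it has infinitely many solutions also when $4s\le N\le 6s$, on every smooth bounded domain and for almost every positive value of the parameter. The result includes the classical problem in dimensions four, five and six.
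\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the number of solutions to the problem
\begin{equation}\label{eq-main}
\left\{\begin{array}{ll}(-\Delta)^su=|u|^{p-1}u+\mu u&\quad\text{in }\Omega,\\ u=0&\quad\text{on }\partial\Omega,\end{array}\right.\qquad p=\frac{N+2s}{N-2s}.
\end{equation}
Here $\Omega\subset\R^N$ is a smooth bounded domain, $\mu>0$, $0<s\le1$, and $(-\Delta)^s$ is the spectral power of the Dirichlet Laplacian. The embedding of the energy space $H^s_0(\Omega)$ into $L^{p+1}(\Omega)$ is not compact, and the effect of this on the solution set depends on the dimension.

We begin with the case $s=1$. For $N\ge4$, Brezis and Nirenberg \cite{BN} found a positive solution whenever $\mu$ lies below the first eigenvalue. For $N\ge7$, Devillanova and Solimini \cite{DS} obtained infinitely many solutions for every $\mu>0$. Their proof rests on the compactness of bounded sequences of solutions to subcritical approximations. This mechanism breaks down for $N=4,5,6$, where a ball carries no radial sign-changing solution if $\mu$ is small \cite{ABP}. In these dimensions Fortunato and Jannelli \cite{FJ} found infinitely many solutions on suitably symmetric domains. On general domains only finite multiplicity seems to be known \cite{DS2,CW,CSZ}. For instance, Clapp and Weth \cite{CW} obtained $(N+1)/2$ pairs of solutions when $\mu$ is not an eigenvalue. For $N=3$, Sun, Wei and Yang \cite{SWY} constructed infinitely many solutions in a ball. The case of a general domain with $N\le6$ is posed by Li, Vaira, Wei and Wu in \cite[Open questions 2 and 4]{LVWW}.

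For $s<1$, positive solutions were obtained by Tan \cite{T} for $s=1/2$ and by Barrios, Colorado, de Pablo and S\'anchez \cite{BCPS} for $N\ge4s$. Choi and Seok \cite{CS}, and also Yan, Yang and Yu \cite{YYY}, proved that \eqref{eq-main} has infinitely many solutions if $N>6s$. Our main result treats the dimensions between these two thresholds, with no assumption on the shape of $\Omega$.

\begin{thm}\label{thm-main}
Let $s\in(0,1]$, $N\ge2$ and $4s\le N\le6s$, and let $\Omega\subset\R^N$ be a smooth bounded domain. Then, for almost every $\mu>0$, the problem \eqref{eq-main} has infinitely many solutions. More precisely, it has a sequence of solutions $\{u_k\}$ such that
\[
\|u_k\|_{H^s_0(\Omega)}\to\infty\quad\text{and}\quad\|u_k\|_{L^2(\Omega)}\to0 .
\]
\end{thm}

\noindent If $N=1\ge4s$, odd reflections of the solutions of \cite{BCPS} on short intervals give infinitely many solutions. So, together with \cite{DS,CS,YYY}, the theorem gives infinitely many solutions for almost every $\mu>0$ in the whole range $N\ge4s$. For $s=1$ the functions $u_k$ change sign for large $k$ (Remark \ref{rem-sign}), which answers the questions of \cite{LVWW} for $N=4,5,6$ and almost every $\mu$. We have not been able to remove the exceptional null set of parameters, and we make no claim for $N<4s$.

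As in \cite{DS,CS}, we pass through subcritical problems. For $T\in[1,\infty]$ we consider
\begin{equation}\label{eq-trunc}
(-\Delta)^su=f_T(u)+\mu u,\quad u\in H^s_0(\Omega),\qquad f_T(u):=\min\{|u|,T\}^{p-\frac32}|u|^{\frac12}u,
\end{equation}
which is \eqref{eq-main} when $T=\infty$. We do not try to prevent bubbling as $T\to\infty$. We only show that the weak limit survives.

\begin{thm}\label{thm-nonvanish}
Let $s,N,\Omega$ be as in Theorem \ref{thm-main}, and suppose that $\mu>0$ is not an eigenvalue of $(-\Delta)^s$. Let $u_j$ be nontrivial solutions of \eqref{eq-trunc} with $T=T_j\in[1,\infty]$. If $\{u_j\}$ is bounded in $H^s_0(\Omega)$, then $\inf_j\|u_j\|_{L^2(\Omega)}>0$.
\end{thm}

\noindent The main task is then to produce solutions of \eqref{eq-trunc} with small $L^2$ norm. For each large power of two $K$ we construct a min-max level just below the energy of $K$ bubbles, which is almost independent of $\mu$. The derivative of this level in $\mu$ controls the $L^2$ norm of a critical point.

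Several ideas are borrowed. The use of the topology of sums of many bubbles goes back to Bahri and Coron \cite{BC}, and levels close to a large multiple of the bubble energy are used for a critical Neumann problem in \cite{Neu}. Alternating signs occur in the symmetric constructions of \cite{FJ,SWY}. Products of spheres indexed by a binary tree are classical in the homology of configuration spaces \cite{CLM} and appear in Gromov's version of the Borsuk-Ulam theorem \cite{G}. Differentiating a min-max level is Struwe's monotonicity trick \cite{St,J}. For $s=1$ and a single bubble, results in the spirit of Theorem \ref{thm-nonvanish} are found in \cite{CP,HLWW}.

Section 2 collects the preliminary material. In Section 3 we state the linking property behind Theorem \ref{thm-main} and explain its origin. It is proved in Sections 4 and 5, and the two theorems are proved in Section 6. Appendix A contains a coercivity estimate, and Appendix B a local Pohozaev inequality.

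\bigskip
\noindent\textbf{Notations.}

\medskip
\noindent - We always assume $N\ge2$ and $4s\le N\le6s$, and we put $a=N-2s$. Thus
\[
s\ge\tfrac13,\qquad 1\le\tfrac N2\le a\le\tfrac{2N}3\le4s,\qquad 2\le p\le3 .
\]

\noindent - Functions on $\Omega$ are extended by zero, and $\|\cdot\|_2$ is the norm of $L^2(\Omega)$.

\noindent - We assume $0\in\Omega$, and fix $r,R>0$ with $\overline{B(0,r)}\subset\Omega\subset B(0,R-1)$.

\noindent - The constants $c,C>0$ may change from line to line, but never depend on the number $K$ of bubbles. Those which may depend on $K$ are written $C_K$.

\section{Functional framework and preliminaries}
\subsection{Function spaces and extensions}
Let $A$ be the Dirichlet Laplacian on $\Omega$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and $L^2$-orthonormal eigenfunctions $\phi_l$. Put $\lambda_0=0$. The operator in \eqref{eq-main} is $A^s$. We write $H=H^s_0(\Omega)=D(A^{s/2})$, with $\|u\|_H^2=\sum\lambda_l^su_l^2$ for $u=\sum u_l\phi_l$. Let $P_n$ be the $L^2$-orthogonal projection onto $E_n=\mathrm{span}\{\phi_1,\dots,\phi_n\}$, where $E_0=\{0\}$.

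We denote by $X$ the homogeneous Sobolev space on $\R^N$, with norm $\|v\|=\|(-\Delta)^{s/2}v\|_{L^2(\R^N)}$ and inner product $\langle\cdot,\cdot\rangle$. It embeds into $L^{p+1}(\R^N)$, and the restriction $X\to L^2(\Omega)$ is compact.

For $s<1$ let $\C=\Omega\times(0,\infty)$, with variable $z=(x,t)$ and measure $d\mathfrak m=\kappa_st^{1-2s}dxdt$. We identify $\Omega$ with $\Omega\times\{0\}$. Let $\mathcal H$ be the completion of $C_c^\infty(\Omega\times[0,\infty))$ for the norm $(\int_\C|\nabla V|^2\dm)^{1/2}$. The $s$-harmonic extension of $u\in H$ has the form
\begin{equation}\label{eq-ext}
\bar u(x,t)=\sum_lu_l\,\theta_s(\sqrt{\lambda_l}\,t)\,\phi_l(x),
\end{equation}
where $\theta_s$ decreases from $\theta_s(0)=1$ to $\theta_s(\infty)=0$. For the right constant $\kappa_s>0$ and all $V\in\mathcal H$,
\begin{equation}\label{eq-trace}
\int_\C\nabla\bar u\cdot\nabla V\dm=\langle u,V|_\Omega\rangle_H,\qquad\|V|_\Omega\|_H^2\le\int_\C|\nabla V|^2\dm .
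\end{equation}
The analogue of \eqref{eq-trace} holds on $\R^N$ with the same $\kappa_s$ (see \cite{CaS,CT,CDDS}). For $s=1$ we set $\C=\Omega$, $z=x$, $d\mathfrak m=dx$, $\mathcal H=H$ and $\bar u=u$, so that \eqref{eq-trace} remains true.

The next comparison is well known (cf.\ \cite{MN}).

\begin{lem}\label{lem-norms}
We have $\|u\|\le\|u\|_H$ for $u\in H$. If $u$ is smooth and supported in a compact set $Q\subset\Omega$, then $\|u\|_H^2\le\|u\|^2+C_Q\|u\|_{L^1}^2$.
\end{lem}
\begin{proof}
We may assume $s<1$. The first claim is the trace inequality on $\R^N$ for the zero extension of $\bar u$. For the second, let $k_t$ and $k^\Omega_t$ be the free and the Dirichlet heat kernels. Then
\[
\|u\|_H^2-\|u\|^2=c_s\int_0^\infty t^{-1-s}\iint(k_t-k_t^\Omega)(x,y)u(x)u(y)\,dxdy\,dt,
\]
and the maximum principle gives $0\le k_t-k_t^\Omega\le C_Q\min\{t,1\}$ on $Q\times Q$.
\end{proof}

Let $F_T(u)=\int_0^uf_T$. We have
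\begin{equation}\label{eq-F}
0\le\tfrac52F_T(u)\le uf_T(u)\le(p+1)F_T(u)\le|u|^{p+1}.
\end{equation}
The solutions of \eqref{eq-trunc} are the critical points of
\[
I_{\mu,T}(u)=\frac12\|u\|_H^2-\frac\mu2\|u\|_2^2-\int_\Omega F_T(u),\qquad u\in H .
\]
We write $I_\mu=I_{\mu,\infty}$, so that $I_{\mu,T}\ge I_\mu$.

\subsection{Bubbles}
Let $U(x)=c_{N,s}(1+|x|^2)^{-a/2}$ be the standard solution of $(-\Delta)^sU=U^p$ on $\R^N$. For a function $f$ put $f_{x,\sigma}=\sigma^{-a/2}f((\cdot-x)/\sigma)$. We set
\[
J(v)=\frac12\|v\|^2-\frac1{p+1}\int_{\R^N}|v|^{p+1},\qquad\beta=J(U)=\frac sN\int_{\R^N}U^{p+1}.
\]
Normalizing $U,\ \partial_1U,\dots,\partial_NU$ and $\frac a2U+x\cdot\nabla U$, we get an orthonormal system $Z^0,\dots,Z^{N+1}$ in $X$ with $|Z^\ell|\le CU$ and $|(-\Delta)^sZ^\ell|\le CU^p$. By \cite{BE,CFW} there is $\Lambda>p$ such that
\begin{equation}\label{eq-gap}
\int_{\R^N}U^{p-1}v^2\le\Lambda^{-1}\|v\|^2\qquad\text{if }\langle v,Z^\ell\rangle=0\text{ for all }\ell .
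\end{equation}
We shall also use the elementary bounds
\begin{gather}
\int_\Omega U_{x,\sigma}+\int_{\R^N}U_{x,\sigma}^p\le C\sigma^{a/2},\label{eq-L1}\\
\langle U_{x,\sigma},U_{y,\sigma'}\rangle=\int_{\R^N}U_{x,\sigma}^pU_{y,\sigma'}\le C\min\Big\{\Big(\frac{\sigma}{\sigma'}\Big)^{a/2},\frac{(\sigma\sigma')^{a/2}}{|x-y|^a}\Big\}.\label{eq-inter}
\end{gather}
The last one follows from $U_{y,\sigma'}\le C\sigma'^{a/2}|\cdot-y|^{-a}$, since $U_{x,\sigma}$ is the Riesz potential of $U^p_{x,\sigma}$.

Finally, define
\[
\Psi(\alpha,b,\tau)=\big(\langle\alpha U_{b,e^\tau}-U,Z^\ell\rangle\big)_{0\le\ell\le N+1},\qquad(\alpha,b,\tau)\in[\tfrac12,\tfrac32]\times\R^N\times\R .
\]
This map is a local diffeomorphism at $(1,0,0)$, and $\|\alpha U_{b,e^\tau}-U\|\to0$ forces $(\alpha,b,\tau)\to(1,0,0)$. Hence every small $\rho>0$ has the two properties
\begin{gather}
\|\alpha U_{b,e^\tau}-U\|\le2\rho,\quad\Psi(\alpha,b,\tau)=0\quad\Longrightarrow\quad(\alpha,b,\tau)=(1,0,0),\label{eq-rho1}\\
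\|v\|\le2\rho\quad\Longrightarrow\quad\|v\|_{L^{p+1}(\R^N)}\le\tfrac14\|U\|_{L^{p+1}(B(0,1))}.\label{eq-rho2}
\end{gather}

\section{Setting and ideas for the proof of Theorem \ref{thm-main}}
Fix an integer $m\ge0$ and numbers
\begin{equation}\label{eq-interval}
\lambda_m^s<\mu_0<\mu_1<\lambda_{m+1}^s .
\end{equation}
Countably many intervals $(\mu_0,\mu_1)$ of this kind cover all positive numbers other than the eigenvalues. So it suffices to prove Theorem \ref{thm-main} for almost every $\mu\in(\mu_0,\mu_1)$. From now on the constants may depend on $N,s,\Omega,\mu_0,\mu_1$. The heart of the proof is the following statement.

\begin{prop}\label{prop-link}
There are $c_1,C_0>0$ with the following property. For every large $K=2^k$ there exist a compact manifold with boundary $\M$ and a continuous map $\gamma_0:\M\to H$, with image bounded in $L^\infty(\Omega)$, such that:
\begin{enumerate}
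\item[(i)] $I_{\mu_0}\circ\gamma_0<K\beta$ on $\M$, and $I_{\mu_0}\circ\gamma_0\le K\beta-c_1$ on $\partial\M$;
\item[(ii)] if $\{\gamma_\theta\}_{0\le\theta\le1}$ is a homotopy of maps $\M\to\{u\in H:I_{\mu_1}(u)\le K\beta\}$ with $\gamma_\theta=\gamma_0$ on $\partial\M$, then
\[
\max_\M I_{\mu_1}\circ\gamma_1\ge K\beta-C_0K^{-1/7}.
\]
\end{enumerate}
\end{prop}

The obstruction in (ii) comes from bubbles of equal size placed on a line with alternating signs. For $\xi=(t_1,\dots,t_K,x',\sigma)\in\R^K\times\R^{N-1}\times(0,\infty)$ with $t_1<\dots<t_K$, put
\[
x_i=(t_i,x'),\qquad U_i=U_{x_i,\sigma},\qquad Z_i^\ell=Z^\ell_{x_i,\sigma},\qquad W_\xi=\sum_{i=1}^K(-1)^iU_i .
\]
We call $W_\xi$ a \emph{chain}. Its interactions are measured by
\[
q_{ij}=\Big(\frac{\sigma}{|t_i-t_j|}\Big)^a,\qquad q_i=q_{i-1,i}+q_{i,i+1},\qquad\E=\E(\xi)=\sum_{i=1}^{K-1}q_{i,i+1}.
\]
Terms with an index outside $\{1,\dots,K\}$ are understood to be zero. For a small constant $\E_0$ chosen in Section 4, let
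\[
\Xi=\{\xi:\ \E(\xi)<\E_0,\ |x_i|<R\text{ for all }i\}\subset\R^{K+N}.
\]

Neighbors in a chain have opposite signs, so their interaction raises the energy. Since the chain has bounded length, its bubbles are very small when $K$ is large, and the term $\mu\|u\|_2^2$ can lower the energy only slightly. Section 4 turns this into a lower bound on a set of finite codimension around the chains, with constants independent of $K$.

In Section 5 we construct $\gamma_0$. Its values are sums of $K$ signed bubbles, any two of which have either distant centers or very different sizes. As $N\ge4s$, the $L^2$ norm of the largest bubble dominates all interactions, which gives (i). The family meets the chains exactly once, and (ii) follows from the invariance of the degree modulo two.

\section{A uniform energy estimate near chains}
Write $W=W_\xi$ and $g=(-\Delta)^sW=\sum(-1)^iU_i^p$. By convexity, for $\vartheta>0$ and $d\ge1$,
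\begin{equation}\label{eq-jensen}
q_{i,i+d}^\vartheta\le d^{-a\vartheta-1}\sum_{j=i}^{i+d-1}q_{j,j+1}^\vartheta,\qquad\text{hence}\qquad\sum_iq_{i,i+d}^\vartheta\le d^{-a\vartheta}\sum_jq_{j,j+1}^\vartheta .
\end{equation}
Let $M_1(x)\ge M_2(x)$ be the two largest of the numbers $U_j(x)$. Let $S_i$ be the slab of points which are closer to $x_i$ than to the other centers. On $S_i$ we have $M_1=U_i$, and $U_j$ decreases as $j$ moves away from $i$ in either direction. The usual bounds for alternating sums show that, on $S_i$,
\begin{equation}\label{eq-alt}
\begin{gathered}
(-1)^iW=U_i-\varphi_i,\qquad|(-1)^ig-U_i^p|\le2M_2^p,\\
0\le(U_{i+1}-U_{i+2})+(U_{i-1}-U_{i-2})\le\varphi_i\le2M_2 .
\end{gathered}
\end{equation}
In particular $|W|\le M_1$. If $\E$ is small, then $B(x_i,\sigma)\subset S_i$, and on this ball
\begin{equation}\label{eq-core}
U_j=c_{N,s}\sigma^{-a/2}q_{ij}\big(1+O(\E^{1/a})\big)\quad(j\ne i),\qquad(-1)^iW\ge\tfrac12U_i .
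\end{equation}
Here and in the next two lemmas, the required smallness of $\E$ depends only on $N$ and $s$.

\begin{lem}\label{lem-chain}
If $\E$ is small, then
\[
J(W)\ge K\beta+c\E,\qquad\big\|g-|W|^{p-1}W\big\|_{L^{(p+1)/p}(\R^N)}\le C\E^{5/6}.
\]
\end{lem}
\begin{proof}
On $S_i$ we have $|x-x_{i\pm1}|\ge\frac12|x_i-x_{i\pm1}|$, so $M_2\le C\sigma^{-a/2}q_i$. Also $U^{p-1/4}$ is integrable, because $a(p-\frac14)=2N-\frac54a>N$. Therefore
\begin{equation}\label{eq-M}
\int_{\R^N}M_1^{p-\frac14}M_2^{\frac54}\le C\sum_iq_i^{5/4}\le C\E^{5/4}.
\end{equation}
By \eqref{eq-alt}, $|g-|W|^{p-1}W|\le CM_1^{p-1}M_2$. Since $\frac{p+1}p\ge\frac54$ and $\frac54\cdot\frac p{p+1}\ge\frac56$, the second claim follows from \eqref{eq-M}.

Next, \eqref{eq-alt} and $p\ge2$ give, on $S_i$,
\[
\frac12gW-\frac{|W|^{p+1}}{p+1}=\frac sNU_i^{p+1}+\frac12U_i^p\varphi_i+O(M_1^{p-1}M_2^2).
\]
As $S_i\supset B(x_i,\frac12\sigma q_i^{-1/a})$, the integral of $U_i^{p+1}$ outside $S_i$ is at most $Cq_i^{N/a}\le Cq_i^{5/4}$. Using $\varphi_i\ge0$ and \eqref{eq-alt}--\eqref{eq-M}, we obtain
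\[
J(W)-K\beta\ge\frac12\sum_i\int_{B(x_i,\sigma)}U_i^p\varphi_i-C\E^{\frac54}\ge c\sum_i(q_{i,i+1}-q_{i,i+2})-C\E^{1+\frac1a}-C\E^{\frac54}.
\]
By \eqref{eq-jensen}, $\sum_iq_{i,i+2}\le\E/2$. This proves the first claim.
\end{proof}

\begin{lem}\label{lem-coercive}
Suppose that $\E$ is small and that $v\in X$ is orthogonal to all $Z_i^\ell$. Then
\[
\int_{\R^N}M_1^{p-1}v^2\le\big(\Lambda^{-1}+C\E^{1/3}\big)\|v\|^2 .
\]
\end{lem}
\noindent For fixed $K$ such an estimate is standard. The uniformity in $K$ is proved in Appendix A.

Fix $\kappa>0$ with $8\kappa\le\min\{1-\mu_1/\lambda_{m+1}^s,\,1-p/\Lambda\}$. By the compactness of $X\to L^2(\Omega)$, we may fix $n\ge m$ such that
\begin{equation}\label{eq-n}
\mu_1\|(1-P_n)(v|_\Omega)\|_2^2\le\kappa\|v\|^2\qquad\text{for all }v\in X .
\end{equation}
For $u\in H$ and $\xi\in\Xi$ define
\begin{align*}
d(u,\xi)&=\|u-P_nu-W_\xi\|+\|P_nu\|_H,\\
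\Phi(u,\xi)&=\Big(\big(\langle u-P_nu-W_\xi,Z_i^\ell\rangle\big)_{i,\ell},\ P_mu\Big)\in\R^{K(N+2)}\times E_m .
\end{align*}

\begin{prop}\label{prop-lower}
There are $\E_0,\rho,c_0,C_0>0$, with $\rho$ satisfying \eqref{eq-rho1} and \eqref{eq-rho2}, such that the following holds for all large even $K$. If $u\in H$, $\xi\in\Xi$, $\Phi(u,\xi)=0$ and $d(u,\xi)\le\rho$, then
\[
I_{\mu_1}(u)\ge K\beta+c_0\big(\E(\xi)+d(u,\xi)^2\big)-C_0K^{-1/7}.
\]
\end{prop}
\begin{proof}
The first inequality in \eqref{eq-jensen}, applied to $q_{1,K}$, gives
\begin{equation}\label{eq-sigma}
\sigma\le CK^{-1-1/a}.
\end{equation}
Since $2a\ge N$ and $2s+2s/a\ge\frac23+\frac12$, it follows that
\begin{equation}\label{eq-L2}
\int_\Omega M_1^2\le\sum_i\int_\Omega U_i^2\le CK\sigma^{2s}|\log\sigma|\le CK^{-1/6}\log K\le CK^{-1/7}.
\end{equation}

Put $w=P_nu$ and $v=u-w-W$, and abbreviate $d=d(u,\xi)$. The functions $w$ and $u-w$ are orthogonal in $H$ and in $L^2(\Omega)$. Moreover $P_mw=0$ and $u-w=(1-P_n)((W+v)|_\Omega)$. So Lemma \ref{lem-norms}, \eqref{eq-n} and \eqref{eq-L2} yield
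\[
\frac12\|u\|_H^2-\frac{\mu_1}2\|u\|_2^2\ge4\kappa\|w\|_H^2+\frac12\|W+v\|^2-\kappa\|v\|^2-CK^{-1/7}.
\]
For each $\eta>0$, Taylor's formula and Young's inequality give the pointwise bound
\[
\frac{|u|^{p+1}}{p+1}\le\frac{|W|^{p+1}}{p+1}+|W|^{p-1}W(v+w)+\frac{p+\eta}2M_1^{p-1}v^2+C_\eta\big(M_1^{p-1}w^2+|v+w|^{p+1}\big).
\]
By Lemma \ref{lem-coercive}, for small $\eta$ and $\E_0$ the third term on the right has integral at most $(\frac12-3\kappa)\|v\|^2$. As $\langle W,v\rangle=\int gv$, we arrive at
\begin{equation}\label{eq-expand}
\begin{split}
I_{\mu_1}(u)\ge{}&J(W)+2\kappa\|v\|^2+4\kappa\|w\|_H^2+\int_{\R^N}(g-|W|^{p-1}W)(v+w)\\
&-\int_\Omega gw-C\int_\Omega M_1^{p-1}w^2-Cd^{p+1}-CK^{-1/7}.
\end{split}
\end{equation}

Since $w\in E_n$, its supremum and its Lipschitz constant on $\R^N$ are at most $C\|w\|_H$. Grouping the bubbles in pairs and using \eqref{eq-L1} and \eqref{eq-sigma}, we find
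\[
\Big|\int_\Omega gw\Big|\le\sum_{i=1}^{K/2}\Big|\int_{\R^N}(U_{2i}^p-U_{2i-1}^p)w\Big|\le C\sigma^{a/2}\|w\|_H\sum_{i=1}^{K/2}(t_{2i}-t_{2i-1})\le CK^{-1}.
\]
Since $p-1\le2$, \eqref{eq-L2} shows that $C\int_\Omega M_1^{p-1}w^2\le\kappa\|w\|_H^2$ for large $K$. With Lemma \ref{lem-chain}, \eqref{eq-expand} becomes
\[
I_{\mu_1}(u)\ge K\beta+c\E+\kappa d^2-C\E^{5/6}d-Cd^{p+1}-CK^{-1/7}.
\]
Finally $C\E^{5/6}d\le\frac\kappa2d^2+C\E^{5/3}$. Taking $\E_0$ and $\rho$ small completes the proof.
\end{proof}

\section{A test family and its degree}
In this section $K=2^k$ is large and fixed, and we prove Proposition \ref{prop-link}.

\subsection{Construction of the family}
Consider the binary tree of words of length at most $k$ in the letters $-,+$, which we also read as $-1,+1$. The $K$ words $\iota=\iota_1\cdots\iota_k$ of length $k$ are the \emph{leaves}. The $K-1$ shorter words $\nu$, including the empty one, are the \emph{nodes}. Let $\mathbb S^N$ be the unit sphere of $\R^{N+1}$. For $\omega=(\omega_\nu)\in(\mathbb S^N)^{K-1}$ set
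\[
\zeta_\iota(\omega)=(y_\iota,h_\iota)=r\sum_{j=1}^k4^{-j}\iota_j\,\omega_{\iota_1\cdots\iota_{j-1}}\in\R^N\times\R .
\]
Then $|\zeta_\iota|\le r/3$. If $\iota$ and $\iota'$ first differ at the $j$-th letter, then
\begin{equation}\label{eq-sep}
|\zeta_\iota-\zeta_{\iota'}|\ge\tfrac43r4^{-j}>r4^{-k}.
\end{equation}
For a node $\nu$ of length $j-1$, we also have
\begin{equation}\label{eq-bary}
2r4^{-j}\omega_\nu=\operatorname{mean}\{\zeta_\iota:\iota\text{ begins with }\nu+\}-\operatorname{mean}\{\zeta_\iota:\iota\text{ begins with }\nu-\}.
\end{equation}

The point $y_\iota$ will be the center of a bubble, and $h_\iota$ will determine its size. Choose $L$ with $\exp(\frac12Lr4^{-k})=3$. For small $\ep>0$ put
\[
\sigma_\iota=\ep^{\exp(Lh_\iota)},\qquad\bar\sigma=\max_\iota\sigma_\iota,\qquad U_\iota=U_{y_\iota,\sigma_\iota}.
\]
Then $\bar\sigma\to0$ uniformly in $\omega$ as $\ep\to0$. By \eqref{eq-sep}, for two distinct leaves either $|y_\iota-y_{\iota'}|\ge\frac12r4^{-k}$, or one of $\sigma_\iota,\sigma_{\iota'}$ is at most the cube of the other. In both cases
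\begin{equation}\label{eq-small}
\int_{\R^N}U_\iota^pU_{\iota'}+\int_\Omega U_\iota U_{\iota'}\le C_K\bar\sigma^a .
\end{equation}
For the first integral, which is symmetric in $\iota,\iota'$, this is \eqref{eq-inter}. For the second, use $U_\iota\le C\bar\sigma^{a/2}|\cdot-y_\iota|^{-a}$ when the centers are apart, and $\|U_\iota\|_{L^1(\Omega)}\|U_{\iota'}\|_{L^\infty}\le C(\sigma_\iota/\sigma_{\iota'})^{a/2}$ when $\sigma_\iota\le\sigma_{\iota'}^3$.

Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,r)$. On
\[
\widetilde\M=(\mathbb S^N)^{K-1}\times[\tfrac12,\tfrac32]^K\times\{\phi\in E_m:\|\phi\|_H\le1\}
\]
we define
\[
\gamma_0(\omega,\alpha,\phi)=\chi V+\phi,\qquad V=\sum_\iota\iota_k\,\alpha_\iota U_\iota .
\]
Thus the sign of each bubble is the last letter of its leaf.

Let $\mathcal G$ be the group of automorphisms of the rooted tree which preserve the last letter of every leaf. For $\mathsf g\in\mathcal G$ and a node $\nu$, let $\varsigma(\mathsf g,\nu)$ be the last letter of $\mathsf g(\nu+)$. These signs are $+$ at the nodes of length $k-1$, and can be prescribed freely at all other nodes. The group acts on $\widetilde\M$ by
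\[
(\mathsf g\omega)_{\mathsf g(\nu)}=\varsigma(\mathsf g,\nu)\,\omega_\nu,\qquad(\mathsf g\alpha)_{\mathsf g(\iota)}=\alpha_\iota,\qquad\mathsf g\phi=\phi .
\]
The action is free. Indeed, if $\mathsf g\neq\mathrm{id}$, a shortest node $\nu$ with $\varsigma(\mathsf g,\nu)=-$ is fixed by $\mathsf g$, and so $(\mathsf g\omega)_\nu=-\omega_\nu$. Moreover $\zeta_{\mathsf g(\iota)}(\mathsf g\omega)=\zeta_\iota(\omega)$. Hence $\gamma_0$ descends to the compact manifold with boundary $\M=\widetilde\M/\mathcal G$. Note that
\[
\dim\M+\dim\Xi=N(K-1)+K+m+(K+N)=K(N+2)+m,
\]
which is the dimension of the target of $\Phi$.

\begin{lem}\label{lem-upper}
There is $c_1>0$, independent of $K$, such that Proposition \ref{prop-link}\,(i) holds for all small $\ep$.
\end{lem}
\begin{proof}
In this proof the constants in $O(\cdot)$ may depend on $K$. The function $(1-\chi)U_\iota$ vanishes on $B(0,r)$, and its $j$-th derivatives are $O(\bar\sigma^{a/2}|x|^{-a-j})$. A dyadic decomposition gives $\|(1-\chi)V\|=O(\bar\sigma^{a/2})$. Also, the integral of $U_\iota^{p+1}$ outside $B(0,r)$ is $O(\bar\sigma^N)$, and hence $\langle V,(1-\chi)V\rangle=O(\bar\sigma^N)$. Together with Lemma \ref{lem-norms}, \eqref{eq-L1} and \eqref{eq-small}, this yields
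\[
\|\chi V\|_H^2\le\|U\|^2\sum_\iota\alpha_\iota^2+O(\bar\sigma^a),\qquad\int_\Omega|\chi V|^{p+1}=\|U\|^2\sum_\iota\alpha_\iota^{p+1}+O(\bar\sigma^a).
\]
Keeping only a bubble of size $\bar\sigma$ among the diagonal terms, and using $2a\ge N$, we get
\[
\|\chi V\|_2^2\ge c\bar\sigma^a\int_{\bar\sigma<|x|<r/2}|x|^{-2a}dx-O(\bar\sigma^a)\ge c\bar\sigma^a|\log\bar\sigma|-O(\bar\sigma^a).
\]
Next, by the convexity of $|u|^{p+1}$, \eqref{eq-interval} and \eqref{eq-L1},
\begin{align*}
I_{\mu_0}(\chi V+\phi)&\le I_{\mu_0}(\chi V)-c\|\phi\|_H^2+\int_\Omega\chi V(A^s\phi-\mu_0\phi)+\int_\Omega|\chi V|^p|\phi|\\
&\le I_{\mu_0}(\chi V)-\frac c2\|\phi\|_H^2+O(\bar\sigma^a).
\end{align*}
Finally $\|U\|^2(\frac{\alpha^2}2-\frac{\alpha^{p+1}}{p+1})\le\beta-c(\alpha-1)^2$ for $\alpha\in[\frac12,\frac32]$. Altogether,
\[
I_{\mu_0}(\gamma_0)\le K\beta-c\Big(\sum_\iota(\alpha_\iota-1)^2+\|\phi\|_H^2\Big)-\bar\sigma^a\big(c|\log\bar\sigma|-C_K\big).
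\]
The last bracket is positive for small $\ep$. On $\partial\M$, either $\|\phi\|_H=1$ or some $|\alpha_\iota-1|$ equals $\frac12$. The lemma follows.
\end{proof}

\subsection{The degree}
We use the Brouwer degree modulo two at the value $0$. It is defined for a continuous map with compact zero set from a $D$-dimensional manifold without boundary, orientable or not, into $\R^D$. It satisfies excision. It is constant along homotopies defined on an open subset of the product of $[0,1]$ with the manifold, provided that the total zero set is compact. We denote by $\M^\circ$ the interior of $\M$.

\begin{lem}\label{lem-degree}
For small $\ep$, the map $(\pi,\xi)\mapsto\Phi(\gamma_0(\pi),\xi)$ has compact zero set and degree one modulo two on
\[
\mathcal O_0=\{(\pi,\xi)\in\M^\circ\times\Xi:\ d(\gamma_0(\pi),\xi)<\rho\}.
\]
\end{lem}
\begin{proof}
By \eqref{eq-L1} and the preceding proof, uniformly on $\M$ as $\ep\to0$,
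\begin{equation}\label{eq-approx}
\|\gamma_0-P_n\gamma_0-V\|\to0,\qquad\|P_n\gamma_0-\phi\|_H\to0 .
\end{equation}
Let $\mathbf e$ be the first coordinate vector of $\R^{N+1}$, and let $\omega^*=(\mathbf e,\dots,\mathbf e)$. Number the leaves $1,\dots,K$ by increasing first coordinate of $\zeta_\iota(\omega^*)$. The $i$-th leaf then ends with the letter $(-1)^i$. We write $y_i,h_i,\sigma_i,\alpha_i$ for its data.

\smallskip
\noindent\emph{Step 1: location of the zeros.} Take a sequence $\ep\to0$ and corresponding zeros $(\pi,\xi)\in\mathcal O_0$. We claim that, along a subsequence and for suitable representatives $(\omega,\alpha,\phi)$ of $\pi$,
\begin{equation}\label{eq-zero}
\omega\to\omega^*,\quad\phi\to0,\quad\Big(\alpha_i,\frac{y_i-x_i}\sigma,\log\frac{\sigma_i}\sigma\Big)\to(1,0,0)\quad\text{for all }i .
\end{equation}
By \eqref{eq-approx} we have $\phi\to0$, $\|V-W_\xi\|\le2\rho$ and $\langle V-W_\xi,Z_i^\ell\rangle\to0$.

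Fix $i$, apply the translation and dilation which take $U_i$ to $U$, and pass to weak limits in $X$. Each rescaled $U_\iota$ tends either strongly to a bubble or weakly to zero. By \eqref{eq-small}, the first case occurs for at most one leaf. So the limit $V^i$ of $V$ is either $0$ or $\iota_k\alpha U_{b,e^\tau}$ for one leaf $\iota=\iota(i)$. The limit of $W_\xi$ is $W^i=\sum_{j\in\mathcal J}(-1)^jU_{b_j,1}$, where $\mathcal J$ is the set of $j$ such that $(x_j-x_i)/\sigma$ has a finite limit $b_j$. This is an interval of integers containing $i$.

By \eqref{eq-core}, $(-1)^jW^i\ge\frac12U_{b_j,1}$ on $B(b_j,1)$ for $j\in\mathcal J$. Since $\|V^i-W^i\|\le2\rho$, \eqref{eq-rho2} shows that $(-1)^jV^i$ is positive somewhere for each $j\in\mathcal J$. But $V^i$ does not change sign. Hence $\mathcal J=\{i\}$ and $V^i=(-1)^i\alpha U_{b,e^\tau}$. The orthogonality relations pass to the limit, and \eqref{eq-rho1} gives $(\alpha,b,\tau)=(1,0,0)$.

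As $|x_i-x_j|/\sigma\to\infty$ for $i\ne j$, the leaves $\iota(i)$ are distinct, and so they exhaust all leaves. In particular $\log(\sigma_\iota/\sigma_{\iota'})\to0$, which forces $h_\iota-h_{\iota'}\to0$. Also $y_{\iota(i)}-x_i\to0$. Thus the limits of $\zeta_{\iota(1)},\dots,\zeta_{\iota(K)}$ lie, in this order, on a line with direction $\mathbf e$. By \eqref{eq-bary}, each $\omega_\nu$ tends to $\pm\mathbf e$. After acting by $\mathcal G$, we may assume that the limit is $\mathbf e$ at all nodes of length at most $k-2$.

If $\nu$ has length $k-1$, then $\zeta_{\nu-}$ and $\zeta_{\nu+}$ are at distance $2r4^{-k}$. By \eqref{eq-sep} they are neighbors on the limiting line. These pairs partition the leaves, so each occupies two places $2i-1,2i$. The leaf $\iota(2i-1)$ ends with $-$, and hence $\omega_\nu\to\mathbf e$ as well. Therefore $\iota(i)$ is the $i$-th leaf, and \eqref{eq-zero} holds.

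\smallskip
\noindent\emph{Step 2: a chart.} Let $\mathcal Q$ be a small closed cube in the variables $((\alpha_i,b_i,\tau_i)_i,\phi)$, centered at $((1,0,0)_i,0)$ and independent of $\ep$. Given a point of $\mathcal Q$, we solve
\begin{equation}\label{eq-chart}
y_i(\omega)=x_i+\sigma b_i,\qquad\sigma_i(\omega)=\sigma e^{\tau_i}\qquad(1\le i\le K)
\end{equation}
for $\xi$ and for $\omega$ near $\omega^*$. Let a prime denote the omission of the first coordinate. The vectors $\omega_\nu'\in\R^N$ are coordinates near $\omega^*$. By \eqref{eq-bary} and a count of dimensions, the linear map $(\omega'_\nu)\mapsto(y_i',h_i)_i$ is an isomorphism onto the subspace $\{\sum y_i'=0,\ \sum h_i=0\}$.

Write $\sigma=\ep^\vartheta$. The second equation in \eqref{eq-chart} reads $e^{Lh_i}=\vartheta+\tau_i/\log\ep$. By monotonicity, $\sum h_i=0$ determines a unique $\vartheta=1+o(1)$, and with it $\sigma$ and the $h_i=o(1)$. The condition $\sum y_i'=0$ gives $x'=-\frac\sigma K\sum b_i'$, and then $y_i'=x'+\sigma b_i'$. This determines $\omega=\omega^*+o(1)$. The first coordinates in \eqref{eq-chart} then determine the $t_i$. By \eqref{eq-sep} they are increasing and $\E(\xi)\to0$.

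We have thus defined, for small $\ep$, a continuous injection $\Theta_\ep:\mathcal Q\to\M^\circ\times\Xi$. By invariance of domain it is a chart on the interior of $\mathcal Q$. By \eqref{eq-approx}, its image lies in $\mathcal O_0$ if $\mathcal Q$ is small. By Step 1, for small $\ep$ all zeros in $\mathcal O_0$ lie in the image of the interior of $\mathcal Q$. Finally, \eqref{eq-approx} and \eqref{eq-inter} show that in this chart our map converges uniformly to
\[
\Big(\big((-1)^i\Psi(\alpha_i,b_i,\tau_i)\big)_i,\ \phi\Big).
\]
For small $\mathcal Q$ this is a diffeomorphism onto its image, vanishing at the center. So the degree is one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-link}]
Take $K$ so large that Proposition \ref{prop-lower} applies, that \eqref{eq-sigma} gives $\sigma\le\frac12$, and that
\begin{equation}\label{eq-K}
2C_0K^{-1/7}<\min\{c_0\E_0,\ c_0\rho^2,\ c_1\}.
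\end{equation}
Fix $\ep$ as in Lemmas \ref{lem-upper} and \ref{lem-degree}. Then (i) holds, and the image of $\gamma_0$ is bounded in $L^\infty(\Omega)$. Given a homotopy as in (ii), let $\mathcal Z$ be the zero set of $\Phi(\gamma_\theta(\pi),\xi)$ in the open set
\[
\{(\theta,\pi,\xi)\in[0,1]\times\M^\circ\times\Xi:\ d(\gamma_\theta(\pi),\xi)<\rho\}.
\]
We check that $\mathcal Z$ is compact. Write $u=\gamma_\theta(\pi)$. On $\mathcal Z$, Proposition \ref{prop-lower}, \eqref{eq-K} and $I_{\mu_1}(u)\le K\beta$ give
\[
\E(\xi)\le\E_0/2,\qquad d(u,\xi)^2\le\rho^2/2,\qquad I_{\mu_1}(u)\ge K\beta-c_1/2 .
\]
By (i), the last inequality keeps $\pi$ away from $\partial\M$. By \eqref{eq-core} and \eqref{eq-rho2},
\[
\|u-P_nu\|_{L^{p+1}(B(x_i,\sigma))}\ge\tfrac14\|U\|_{L^{p+1}(B(0,1))}\qquad\text{for all }i .
\]
The functions $u-P_nu$ vanish outside $\Omega$ and stay in a compact subset of $L^{p+1}$. Hence $|x_i|\le R-\frac12$, and $\sigma$ is bounded away from zero. The bound on $\E$ then keeps the gaps $t_{i+1}-t_i$ away from zero. So $\mathcal Z$ is compact.

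By Lemma \ref{lem-degree} and homotopy invariance, $\mathcal Z$ contains a point with $\theta=1$. Proposition \ref{prop-lower} at this point gives (ii).
\end{proof}

\section{Completion of the proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-nonvanish}]
Suppose that $\|u_j\|_2\to0$ along a subsequence. Put $w_j=u_j/\|u_j\|_2$, so that
\[
A^sw_j=(\mu+b_j)w_j,\qquad0\le b_j\le|u_j|^{p-1}.
\]
We may assume that $w_j\rightharpoonup w$ in $L^2(\Omega)$ and that $|u_j|^{p+1}dx$ converges weakly to a finite measure on $\overline\Omega$. Let $\Sigma$ be the finite set of its atoms of mass at least $\delta_0$, where $\delta_0=\delta_0(N,s)$ is small.

\smallskip
\noindent\emph{Step 1: estimates away from $\Sigma$.} For a smooth cut-off function $\eta$, testing with $\eta^2\bar w_j$ in \eqref{eq-trace} gives
\[
\int_\C|\nabla(\eta\bar w_j)|^2\dm=\int_\Omega(\mu+b_j)\eta^2w_j^2+\int_\C|\nabla\eta|^2\bar w_j^2\dm .
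\]
Suppose that $\eta$ is supported in a small ball centered at a point of $\overline\C\setminus\Sigma$. Then the $L^{N/2s}$ norm of $b_j$ on $\Omega\cap\operatorname{supp}\eta$ is small for large $j$. By the H\"older, Sobolev and trace inequalities the term with $b_j$ can be absorbed, and so
\begin{equation}\label{eq-cacc}
\|\eta w_j\|_H^2\le\int_\C|\nabla(\eta\bar w_j)|^2\dm\le2\mu\int_\Omega\eta^2w_j^2+2\int_\C|\nabla\eta|^2\bar w_j^2\dm .
\end{equation}
The right side is bounded, because for $s<1$ \eqref{eq-ext} gives $\|\bar w_j(\cdot,t)\|_2\le1$. Thus, on compact subsets of $\overline\Omega\setminus\Sigma$, the sequence $w_j$ is bounded in $L^{p+1}$ and converges to $w$ in $L^2$. On such sets $u_j\to0$ in $L^{p+1}$, and therefore $b_j\to0$ in $L^{N/2s}$.

\smallskip
\noindent\emph{Step 2: $w=0$.} Let $\eta_\delta$ be a sum of standard cut-off functions at scale $\delta$ around the points of $\Sigma$, equal to $1$ near $\Sigma$. Testing the equation with $(1-\eta_\delta)\phi_l\in D(A)$ and using Step 1, we get
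\[
\int_\Omega w\,(A^s-\mu)\big((1-\eta_\delta)\phi_l\big)=0 .
\]
Since $N\ge4s$,
\[
\|A^s(\eta_\delta\phi_l)\|_2\le\|\eta_\delta\phi_l\|_2^{1-s}\,\|A(\eta_\delta\phi_l)\|_2^s\le C_l\,\delta^{\frac N2-2s}\le C_l .
\]
As $\eta_\delta\phi_l\to0$ in $L^2(\Omega)$ when $\delta\to0$, it follows that $A^s(\eta_\delta\phi_l)\rightharpoonup0$. Hence $(\lambda_l^s-\mu)\int_\Omega w\phi_l=0$ for every $l$, and $w=0$.

Consequently $\int_Q\bar w_j^2\dm\to0$ for every compact $Q\subset\overline\C\setminus\Sigma$. For $s=1$ this is contained in Step 1. For $s<1$ it follows from \eqref{eq-ext} by dominated convergence, since $w_j\rightharpoonup0$ implies $\|\bar w_j(\cdot,t)\|_2\to0$ for each $t>0$. Returning to \eqref{eq-cacc}, we conclude that
\begin{equation}\label{eq-away}
\int_Q\big(|\nabla\bar w_j|^2+\bar w_j^2\big)\dm+\int_{Q\cap\Omega}\big(1+|u_j|^{p-1}\big)w_j^2\to0 .
\end{equation}

\noindent\emph{Step 3: the points of $\Sigma$.} Apply Lemma \ref{lem-poho} to $u_j$ at a point of $\Sigma$, with $\psi$ supported away from the other points of $\Sigma$, and divide by $\|u_j\|_2^2$. By \eqref{eq-away}, $\int_\Omega\psi w_j^2\to0$. Together with \eqref{eq-away} this gives $\|w_j\|_2\to0$, which contradicts $\|w_j\|_2=1$.
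\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $K=2^k$ be large and put $\delta_K=C_0K^{-1/7}<c_1$. Let $\Gamma$ be the set of all end maps $\gamma_1$ of the homotopies in Proposition \ref{prop-link}\,(ii). For $\mu\in[\mu_0,\mu_1]$ and integers $T\ge\sup_\M\|\gamma_0\|_{L^\infty}$, define
\[
c_T(\mu)=\inf_{\gamma\in\Gamma}\max_\M I_{\mu,T}\circ\gamma .
\]
This is a nonincreasing function of $\mu$. We have $I_{\mu,T}\ge I_{\mu_1}$ on $H$, and $I_{\mu,T}\le I_{\mu_0}$ on the image of $\gamma_0$. So Proposition \ref{prop-link} gives
\begin{equation}\label{eq-window}
K\beta-\delta_K\le c_T(\mu)<K\beta,\qquad\text{hence}\qquad\int_{\mu_0}^{\mu_1}|c_T'(\mu)|\,d\mu\le\delta_K .
\end{equation}
By \eqref{eq-F}, we also have
\begin{equation}\label{eq-AR}
I_{\mu,T}(u)-\tfrac25I_{\mu,T}'(u)u\ge\tfrac1{10}\big(\|u\|_H^2-\mu\|u\|_2^2\big).
\end{equation}

\smallskip
\noindent\emph{Step 1: the truncated problem.} Suppose that $c_T$ is differentiable at $\mu\in(\mu_0,\mu_1)$ and that $|c_T'(\mu)|<D$. We claim that $I=I_{\mu,T}$ has a critical point at the level $c_*=c_T(\mu)$ in the set $\mathcal S=\{u\in H:\|u\|_2^2\le2D\}$.

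By \eqref{eq-AR}, a Palais-Smale sequence which is bounded in $L^2(\Omega)$ is bounded in $H$. It has a convergent subsequence because $f_T$ is subcritical. If the claim fails, there is therefore $\delta>0$ such that $\|I'(u)\|\ge\delta$ whenever $|I(u)-c_*|\le\delta$ and $\operatorname{dist}_H(u,\mathcal S)\le2\delta$.

Choose $\eta>0$ with $|c_T'(\mu)|<D-\eta$. For small $\tau>0$ there is $\gamma\in\Gamma$ such that
\[
\max_\M I\circ\gamma\le\max_\M I_{\mu-\tau,T}\circ\gamma\le c_*+(D-\eta)\tau<K\beta .
\]
If $u\in\gamma(\M)$ and $I(u)\ge c_*-\eta\tau$, then $\frac\tau2\|u\|_2^2=I_{\mu-\tau,T}(u)-I(u)\le D\tau$, that is, $u\in\mathcal S$. For small $\tau$, the quantitative deformation lemma \cite[Lemma 2.3]{W} provides a deformation of $H$ which does not increase $I$, fixes $\{I<c_*-2D\tau\}$, and moves $\mathcal S\cap\{I\le c_*+D\tau\}$ into $\{I\le c_*-D\tau\}$. It fixes $\gamma_0(\partial\M)$, as $\delta_K<c_1$. Along the deformation of $\gamma$ we have $I_{\mu_1}\le I<K\beta$. So the deformed map belongs to $\Gamma$, and $I\le c_*-\eta\tau$ on its image. This contradicts the definition of $c_*$.

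\smallskip
\noindent\emph{Step 2: the limit $T\to\infty$.} Discard the null set of those $\mu$ at which some $c_T$, for some $K$, is not differentiable. By \eqref{eq-window} and Fatou's lemma, the set
\[
\mathcal N_k=\Big\{\mu\in(\mu_0,\mu_1):\ \liminf_{T\to\infty}|c_T'(\mu)|\ge\delta_K^{1/2}\Big\}
\]
has measure at most $\delta_K^{1/2}$. Let $\mu\notin\mathcal N_k$. By Step 1, along a sequence $T\to\infty$ there are solutions $v_T$ of \eqref{eq-trunc} with
\[
0<I_{\mu,T}(v_T)<K\beta,\qquad\|v_T\|_2^2\le2\delta_K^{1/2}.
\]
They are nontrivial, and bounded in $H$ by \eqref{eq-AR}. A subsequence converges to some $u_k$ weakly in $H$, strongly in $L^2(\Omega)$ and almost everywhere. Then $f_T(v_T)\rightharpoonup|u_k|^{p-1}u_k$ in $L^{(p+1)/p}(\Omega)$, so $u_k$ solves \eqref{eq-main}. By Theorem \ref{thm-nonvanish},
\begin{equation}\label{eq-final}
0<\|u_k\|_2^2\le2\delta_K^{1/2}\le C\,2^{-k/14}.
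\end{equation}

\noindent\emph{Step 3: the limit $k\to\infty$.} The measures of the sets $\mathcal N_k$ are summable. By the Borel-Cantelli lemma, almost every $\mu\in(\mu_0,\mu_1)$ belongs to only finitely many of them. For such $\mu$ we have solutions $u_k$ satisfying \eqref{eq-final} for all large $k$. In particular there are infinitely many solutions. By Theorem \ref{thm-nonvanish} with $T_j=\infty$, no subsequence of $\{u_k\}$ is bounded in $H$. The proof is complete.
\end{proof}

\begin{rem}\label{rem-sign}
If $\mu\ge\lambda_1^s$, testing with $\phi_1$ shows that every nontrivial solution changes sign. If $s=1$, the $u_k$ change sign for large $k$ also when $\mu<\lambda_1$, because positive solutions $u$ have bounded energy. Indeed, testing with $\phi_1$ bounds $\int u^p\phi_1$. Since $(u^p+\mu u)/u^p$ is decreasing in $u$, the boundary estimate of \cite{FLN} then bounds $u$ outside some set $\Omega'=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge4\delta\}$. If $\max u$ is large, it is attained at a point $x_0\in\Omega'$, and the Harnack type inequality of \cite{CL,LZ} gives $u(x_0)\inf_{B(x_0,2\delta)}u\le C$. By Green's representation this infimum is at least $c\int_{\Omega'}u^p$. Hence $\int_{\Omega'}u^{p+1}\le C$.
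\end{rem}

\appendix

\section{Proof of Lemma \ref{lem-coercive}}
Let $D_i=B(x_i,\sigma q_i^{-1/N})$. For $j\ne i$ we have $q_i\ge q_{ij}$, so the radius of $D_i$ is at most
\[
|x_i-x_j|\,q_{ij}^{\frac1a-\frac1N}\le\tfrac14|x_i-x_j| .
\]
In particular $M_1=U_i$ on $D_i$. The integral of $U_i^{p+1}$ outside $D_i$ is at most $Cq_i$. Hence, by the H\"older and Sobolev inequalities,
\[
\int_{\R^N\setminus\bigcup D_i}M_1^{p-1}v^2\le C\E^{2s/N}\|v\|^2\le C\E^{1/3}\|v\|^2 .
\]
It remains to estimate $Q=\sum Q_i$, where $Q_i=\int_{D_i}U_i^{p-1}v^2$.

Put $f_i=\mathbf 1_{D_i}U_i^{p-1}v$, and let $k_i=(-\Delta)^{-s}f_i\in X$ be its Riesz potential. Let
\[
\tilde k_i=k_i-\sum_\ell c_{i\ell}Z_i^\ell,\qquad c_{i\ell}=\langle k_i,Z_i^\ell\rangle=\int f_iZ_i^\ell .
\]
By the Cauchy-Schwarz inequality, $|c_{i\ell}|\le CQ_i^{1/2}$. Since $\tilde k_i$ is orthogonal to the $Z_i^\ell$, \eqref{eq-gap} gives
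\[
\|\tilde k_i\|^2=\int f_i\tilde k_i\le Q_i^{1/2}\Big(\int U_i^{p-1}\tilde k_i^2\Big)^{1/2}\le(Q_i/\Lambda)^{1/2}\|\tilde k_i\| .
\]
Thus $\|\tilde k_i\|^2\le Q_i/\Lambda$.

As $4s\ge2N/3$, we have $U^{p-1}(x)\le C|x|^{-2N/3}$. Therefore $\int_{D_i}U_i^{p-1}\le C\sigma^aq_i^{-1/3}$, and
\[
\|f_i\|_{L^1}\le C\sigma^{a/2}q_{ij}^{-1/6}Q_i^{1/2}\qquad\text{for every }j\ne i .
\]
For $i\ne j$, the separation of the balls and \eqref{eq-inter} yield
\[
|\langle k_i,k_j\rangle|\le C\frac{\|f_i\|_{L^1}\|f_j\|_{L^1}}{|x_i-x_j|^a},\quad|\langle k_i,Z_j^\ell\rangle|\le C\frac{\sigma^{a/2}\|f_i\|_{L^1}}{|x_i-x_j|^a},\quad|\langle Z_i^\ell,Z_j^{\ell'}\rangle|\le Cq_{ij}.
\]
Consequently $|\langle\tilde k_i,\tilde k_j\rangle|\le Cq_{ij}^{2/3}(Q_iQ_j)^{1/2}$. Since $4a/3>1$, \eqref{eq-jensen} gives $\sum_{i\ne j}q_{ij}^{4/3}\le C\E^{4/3}$. So, by the Cauchy-Schwarz inequality,
\[
\Big\|\sum_i\tilde k_i\Big\|^2\le\big(\Lambda^{-1}+C\E^{2/3}\big)Q .
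\]
Finally, as $v$ is orthogonal to all $Z_i^\ell$,
\[
Q=\sum_i\langle k_i,v\rangle=\Big\langle\sum_i\tilde k_i,v\Big\rangle\le\big(\Lambda^{-1}+C\E^{2/3}\big)^{1/2}Q^{1/2}\|v\| .
\]
This proves the lemma.\qed

\section{A local Pohozaev inequality}
We derive the inequality from a one-sided variation of the domain, so that little regularity is needed at the boundary.

\begin{lem}\label{lem-reg}
Every solution $u$ of \eqref{eq-trunc} belongs to $L^\infty(\Omega)\cap H^{2/3}(\R^N)$.
\end{lem}
\begin{proof}
We have $u=A^{-s}(bu)$ with $b\in L^{N/2s}(\Omega)$, and the kernel of $A^{-s}$ lies between $0$ and $C|x-y|^{-a}$. Given $q\in[p+1,\infty)$, split $b=b_1+b_2$ with $b_2$ bounded and $b_1$ small in $L^{N/2s}$. By the Hardy-Littlewood-Sobolev inequality, $v\mapsto A^{-s}(b_1v)$ is then a contraction on both $L^q$ and $L^{p+1}$. So $u\in L^q$ as soon as $A^{-s}(b_2u)\in L^q$. Iterating, we get $u\in L^q$ for all $q<\infty$, and then $u\in L^\infty$. Hence $u\in D(A^s)\subset D(A^{1/3})$. The first part of Lemma \ref{lem-norms}, whose proof applies equally to the order $2/3$, gives $u\in H^{2/3}(\R^N)$.
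\end{proof}

\begin{lem}\label{lem-poho}
Let $x_*\in\overline\Omega$. Let $\psi\ge0$ be a smooth function of $z$, equal to $1$ near $x_*$ and supported in a sufficiently small ball centered at $x_*$. Put $Q=\overline\C\cap\operatorname{supp}\nabla\psi$. Then every solution $u$ of \eqref{eq-trunc} satisfies
\[
s\mu\int_\Omega\psi u^2\le C\mathcal R,\qquad\mathcal R:=\int_Q\big(|\nabla\bar u|^2+\bar u^2\big)\dm+\int_{Q\cap\Omega}\big(u^2+|u|^{p+1}\big).
\]
The radius of the ball and the constant $C$ do not depend on $u$ or $T$.
\end{lem}
\begin{proof}
Let $\mathbf n$ be the outer unit normal of $\Omega$. Put $x_0=x_*$ if $x_*\in\Omega$, and $x_0=x_*+\mathbf n(x_*)$ if $x_*\in\partial\Omega$. For $s<1$ we regard $x_0$ as a point of $\{t=0\}$. If the support of $\psi$ is small, the field $Y(z)=\psi(z)(z-x_0)$ satisfies $Y\cdot\mathbf n\le0$ on the lateral boundary of $\C$. So its flow $\Pi_\tau$ maps $\C$ into itself for $\tau\ge0$, and for $s<1$ it preserves $\{t=0\}$. Extending $\bar u$ by zero, we get $\bar u^\tau:=\bar u\circ\Pi_\tau^{-1}\in\mathcal H$. Let $u^\tau$ be its trace.

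By Lemma \ref{lem-reg} and interpolation between $L^2(\R^N)$ and $H^1(\R^N)$, we have $\|u^\tau-u\|_2=O(\tau^{2/3})$. Put $G(u)=\frac\mu2u^2+F_T(u)$. Since $u$ is bounded and $G'$ is locally Lipschitz, \eqref{eq-trace} gives
\begin{align*}
\frac12\int_\C\big(|\nabla\bar u^\tau|^2-|\nabla\bar u|^2\big)\dm&\ge\int_\C\nabla\bar u\cdot\nabla(\bar u^\tau-\bar u)\dm=\int_\Omega G'(u)(u^\tau-u)\\
&=\int_\Omega\big(G(u^\tau)-G(u)\big)+O(\tau^{4/3}).
\end{align*}
We change variables by $\Pi_\tau$, divide by $\tau$, and let $\tau\downarrow0$. The terms containing $\nabla\psi$ are bounded by $C\mathcal R$. Apart from these, the measure $d\mathfrak m$ expands at the rate $(N+2-2s)\psi$, the squared gradient changes at the rate $-2\psi$, and the measure $dx$ on $\Omega$ expands at the rate $N\psi$. Hence
\[
\frac a2\int_\C\psi|\nabla\bar u|^2\dm\ge N\int_\Omega\psi\,G(u)-C\mathcal R .
\]
On the other hand, testing the equation with $\psi\bar u$ gives
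\[
\int_\C\psi|\nabla\bar u|^2\dm\le\int_\Omega\psi\,uG'(u)+C\mathcal R .
\]
Since $\frac a2=\frac N{p+1}$, \eqref{eq-F} shows that $NG(u)-\frac a2uG'(u)\ge s\mu u^2$. The lemma follows.
\end{proof}

\end{document}
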